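\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{titlesec}
\titleformat*{\section}{\large\bfseries}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Ex}[theorem]{Example}
\newtheorem{Rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dm}{\,\frac{dx\,dt}{t}}

\begin{document}

\begin{center}
{\Large Regularization in Transitive Lie Pseudo-groups}
\end{center}
\begin{center}
Claude\\
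Autonomous unpublished manuscript
\end{center}

\vskip 0.5cm\noindent
{\bf Keywords}: Lie pseudo-groups, equivalence problems, $G$-structures, smooth approximation
\vskip 0.25cm\noindent
{\bf 2020 Mathematics subject classification}: 58H05, 53C10, 58D05, 35L72

\vskip 0.5cm

\begin{abstract}
We prove that every $C^q$ equivalence between two smooth geometric structures of order $q$ with transitive infinitesimal symmetries is, on compact sets, a $C^q$ limit of $C^\infty$ equivalences. In particular, the smooth elements of a closed transitive Lie pseudo-group are locally dense among all classical solutions of its determining equations. On closed manifolds this contains Avila's regularization theorem for $C^1$ volume preserving maps and Zehnder's for symplectic maps. We also show that these pseudo-groups are closed in the $C^1$ topology, whatever their order. Both results come from one damped wave equation for diffeomorphisms, which smooths its initial data and preserves every structure admitting the vector fields from which it is built.
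\end{abstract}

\section{Introduction}

A Lie pseudo-group is given by determining equations of some order $q$, and these make sense for transformations of class $C^q$. Cartan's equivalence method and the equivariant moving frame, \cite{OP}, work instead with jets of all orders. So does Arnaldsson's synthesis of the two, \cite{A1,A2}, in which the congruence problem is solved, and the Lie--Tresse theorem proved, in the analytic category. This paper asks whether the smooth theory accounts for all solutions of the determining equations. Is every $C^q$ solution a limit of smooth ones?

If the equations determine all derivatives of top order then every solution is smooth. For infinite pseudo-groups the question is hard even in the classical cases. Palis and Pugh, \cite{PP}, raised it for symplectic and for volume preserving maps. Zehnder, \cite{Ze}, settled the symplectic case, and the volume preserving case in classes above $C^1$. The $C^1$ volume preserving case stayed open for some thirty years, until the work of Avila, \cite{Av}. The obvious plan is to mollify the map and then correct it. This runs into the examples of Burago and Kleiner, \cite{BK}, and McMullen, \cite{Mc}, which show that a uniformly small error in the Jacobian cannot always be removed by a $C^1$-small correction. Zehnder uses generating functions in the symplectic case, and Avila uses a cut-and-paste construction. Neither device is available for a general pseudo-group, whose equations are overdetermined and which may have no compactly supported elements.

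We answer the question for all homogeneous structures at once, where \emph{homogeneous} means that the infinitesimal symmetries span every tangent space. Theorem \ref{thm:main} states that \emph{a $C^q$ equivalence of homogeneous structures of order $q$ is, on every relatively compact open set, a $C^q$ limit of smooth equivalences}. The structure may be a tensor field, a distribution, a $G$-structure for any closed group $G$, or an object of higher order. We assume no flatness, ellipticity, algebraicity or analyticity. Volume forms and symplectic forms are always homogeneous, so on closed manifolds we get new proofs of the theorems of Avila and Zehnder in the classes $C^q$. To our knowledge the result is new already for the inclusion $D\p\in G$ on a domain in $\R^n$, with $G$ a general closed linear group. Two examples show that homogeneity can neither be dropped nor, for the global statement, be replaced by local homogeneity.

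Our second result, Theorem \ref{thm:closed}, goes in the other direction: \emph{a smooth local diffeomorphism that is a $C^1$ limit of smooth equivalences is an equivalence}, whatever the order of the structures. Such a limit of elements of a closed transitive Lie pseudo-group therefore preserves the differential invariants of all orders. In fact uniform convergence suffices when the first derivatives stay near those of the limit. For particular structures no condition on derivatives is needed. This is the Eliashberg--Gromov theorem for symplectic forms, \cite{El,Gr}; see \cite{Jo} for Poisson structures and \cite{FM} for parabolic geometries. We do not prove such $C^0$ rigidity in general. Nor do we recover the Whitney-topology and relative versions of Avila's theorem.

The proofs use no classification or structure theory. Equivalences carry symmetries to symmetries, and the bracket of two symmetries is a symmetry. From these two facts we build an evolution equation for local diffeomorphisms that preserves the class of equivalences. Its linearization is the classical Euler--Poisson--Darboux equation, which smooths and has finite speed of propagation, so it suits locally defined maps. We control it in a scale invariant Carleson norm, an idea we take from the work of Koch and Tataru, \cite{KT}, and Koch and Lamm, \cite{KL}, on parabolic equations with rough data. Other flows designed to stay within a class of maps, or within an orbit of a diffeomorphism group, appear in \cite{AC,Br}.

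Section \ref{sec:flow} introduces the structures and the flow, and solves the flow with bounds that do not depend on the high derivatives of the data. Section \ref{sec:reg} proves the two theorems and gives examples. The linear estimate on which everything rests is proved in the Appendix.

\section{Lie pseudo-groups and the smoothing flow}\label{sec:flow}

Smooth means $C^\infty$. The manifolds $M$ and $M'$ are smooth, of dimension $n$ and without boundary. We write $\nabla$ for derivatives in the space variables $x$, $D\psi$ for the Jacobian matrix, and $\partial=(\partial_t,\nabla)$. Repeated indices $j,k$ in differential operators are summed.

\subsection{Structures and pseudo-groups}

Let $q\geq1$, let $G^q$ be the group of invertible $q$-jets of maps $(\R^n,0)\to(\R^n,0)$, and let $Q$ be a manifold on which $G^q$ acts smoothly. A \emph{structure of order $q$} on $M$ is a smooth section $\sigma$ of the bundle with fiber $Q$ associated with the bundle of $q$-frames. In local coordinates $\sigma$ is a map into $Q$. If $\sigma'$ is a structure on $M'$ with the same fiber, and $\p:M\to M'$ is a local diffeomorphism of class $C^q$, then
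\[
(\p^*\sigma')(x)=(j^q_x\p)^{-1}\cdot\sigma'(\p(x))
\]
is a smooth function of the jet $j^q_x\p$. A structure of order $q$ is also a structure of each higher order.

\begin{definition}
An \emph{equivalence} from $\sigma$ to $\sigma'$ is a local diffeomorphism $\p$ of class $C^q$, from an open subset of $M$ to $M'$, with $\p^*\sigma'=\sigma$. A \emph{symmetry} of $\sigma$ is a smooth vector field whose local flow preserves $\sigma$. We call $\sigma$ \emph{homogeneous} if the symmetries defined on all of $M$ span every tangent space. They need not be complete.
\end{definition}

\begin{Rem}\label{rem:pg}
Let $\cH$ be a Lie pseudo-group on $M$ as in \cite{A2}, with analytic, formally integrable determining equations of order at most $q$. Suppose that its groupoid of $q$-jets $\cH_q$ is transitive, and closed in the groupoid of all invertible $q$-jets. We then call $\cH$ \emph{closed and transitive}. The $\cH_q$-orbit of a $q$-frame is a principal subbundle with a closed group $G\subset G^q$, that is, a structure with fiber $G^q/G$. Its self-equivalences are exactly the $C^q$ solutions of the determining equations. By the Cartan--K\"ahler theorem for the linearized equations, this structure is homogeneous on a neighborhood of each point.
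\end{Rem}

In coordinates on $M$ and $Q$, the Lie derivative of a structure $z$ along a vector field $Y$ is
\[
\Lie_Yz=Y\cdot\nabla z-\rho(z)[Y],
\]
where $\rho(z)[Y]$ is smooth in $z$ and linear in the derivatives of $Y$ of orders $1$ to $q$. Thus $Y$ is a symmetry of $\sigma$ if and only if it solves the linear system $\Lie_Y\sigma=0$. The value $\Lie_Yz$ is a vertical vector field along $z$. On such a field $h$ we let $\Lie_Y$ act by linearization,
\[
\Lie_Yh=Y\cdot\nabla h-(\rho'(z)h)[Y].
\]
With this convention the familiar identity for tensors holds for all structures, \cite[\S50]{KMS}:
\begin{equation}\label{eq:bracket}
\Lie_{[Y,W]}z=\Lie_Y\Lie_Wz-\Lie_W\Lie_Yz.
\end{equation}

\subsection{The flow}

Let $a_1,\dots,a_m$ be symmetries of $\sigma$ and $b_1,\dots,b_m$ symmetries of $\sigma'$, defined on the open sets under consideration. For a family of local diffeomorphisms $\psi(\cdot,t)$, $t>0$, put
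\[
\xi=(D\psi)^{-1}\psi_t,\qquad \beta_i=\psi^*b_i,\qquad
g^{jk}=\frac12\sum_i\big(\beta_i^ja_i^k+\beta_i^ka_i^j\big).
\]
We call a local diffeomorphism \emph{positive} at a point if its tensor $g$ is positive definite there. This is an open condition on the $1$-jet. The \emph{smoothing flow} is the equation
\begin{equation}\label{eq:flow}
\xi_t+\frac Nt\,\xi=\sum_i[\beta_i,a_i],
\end{equation}
where $N$ is a constant, fixed in (\ref{eq:N}) below. It does not depend on coordinates.

To write it in coordinates, differentiate $\psi_t=D\psi\,\xi$ in $t$, and $D\psi\,\beta_i=b_i\circ\psi$ along $a_i$. The result is
\begin{equation}\label{eq:L}
L\psi=R,\qquad L=\partial_t^2+\frac Nt\,\partial_t-\xi^j\partial_j\partial_t-g^{jk}\partial_j\partial_k,
\end{equation}
where $R=\sum_i\big(D\psi\,Da_i\,\beta_i-Db_i(\psi)\,D\psi\,a_i\big)$ depends only on $(x,\psi,D\psi)$. Where $\psi$ is positive, this is a quasilinear wave equation with scalar principal part.

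\begin{Ex}
For $a_i=b_i=\partial_i$ on $\R^n$ the flow reads
\[
\psi_{tt}+\frac Nt\,\psi_t-\big((D\psi)^{-1}\psi_t\big)\cdot\nabla\psi_t=\big((D\psi)^{-1}\big)_{jk}\,\partial_j\partial_k\psi.
\]
Its linearization at the identity is $f_{tt}+(N/t)f_t=\Delta f$. This single equation serves for all translation invariant structures.
\end{Ex}

The point of (\ref{eq:flow}) is that the failure of $\psi$ to be an equivalence solves a homogeneous linear equation with the same operator $L$.

\begin{lemma}\label{lem:defect}
Let $\psi$ be a smooth solution of (\ref{eq:flow}). Suppose that $z=\psi^*\sigma'$ and $\sigma$ take values in one convex chart of $Q$, and put $Z=z-\sigma$. Then
\begin{equation}\label{eq:defect}
LZ=B\cdot\partial Z+AZ.
\end{equation}
The matrices $A$ and $B$ are affine functions of $(\nabla^{q+1}\psi,\nabla^q\psi_t)$, with coefficients that are smooth functions of $(x,\nabla^{\leq q}\psi,\nabla^{<q}\psi_t)$.
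\end{lemma}

\begin{proof}
By naturality, $z_t=\Lie_\xi z$ and $\Lie_{\beta_i}z=\psi^*\Lie_{b_i}\sigma'=0$. Differentiating the first relation gives $z_{tt}=\Lie_{\xi_t}z+\Lie_\xi z_t$. Now (\ref{eq:flow}), (\ref{eq:bracket}) and the second relation yield
\[
z_{tt}+\frac Nt\,z_t-\Lie_\xi z_t=\sum_i\Lie_{\beta_i}\Lie_{a_i}z.
\]
Here $z_t=Z_t$. Since $\Lie_{a_i}\sigma=0$, we also have
\[
\Lie_{a_i}z=a_i\cdot\nabla Z-\big(\rho(z)-\rho(\sigma)\big)[a_i]=a_i\cdot\nabla Z+A_i(x,z)Z
\]
with $A_i$ smooth. Substitution gives (\ref{eq:defect}). The quantities $\nabla^{q+1}\psi$ and $\nabla^q\psi_t$ enter $A$ and $B$ only through $\nabla z$, $\nabla^q\beta_i$ and $\nabla^q\xi$, and they do so linearly.
\end{proof}

\subsection{Rough initial data}\label{sec:rough}

Fix an integer $K\geq n+1$ and put
\begin{equation}\label{eq:N}
\mu=8K+6,\qquad N=4\mu+1,\qquad c=16.
\end{equation}
We work on truncated pyramids
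\[
\Omega=\Omega(x_0,r,s,\tau)=\{(x,t)~|~s\leq t\leq\tau,\ |x-x_0|_\infty\leq r-ct\},
\]
where $0<s<\tau\leq1$ and $2c\tau\leq r\leq\infty$. For $(y,T)\in\Omega$ let
\[
P(y,T)=\{(x,t)\in\Omega~|~t\leq T,\ |x-y|_\infty\leq c(2T-t)\}.
\]
The slice $P_t(y,T)$ at time $t$ is a box with sides between $cT$ and $4cT$, whose faces move inward with speed $c$. For a function $h$ on $\Omega$ define
\begin{align*}
\|h\|^2&=\sup_{(y,T)\in\Omega}T^{-n}\sum_{|\gamma|\leq K}\int_{P_T(y,T)}|T^{|\gamma|}\nabla^\gamma h|^2\,dx,\\
[h]^2&=\sup_{(y,T)\in\Omega}T^{-n}\sum_{|\gamma|\leq K}\iint_{P(y,T)}|t^{|\gamma|}\nabla^\gamma h|^2\dm,\\
\tn{h}&=\|h\|+\|t\partial h\|+[t\partial h].
\end{align*}
Let $I(h)$ denote $\|h\|+\|t\partial h\|$ with the suprema restricted to $T=s$. It measures the initial data.

Cut each slice at time $t$ into boxes with sides between $t$ and $2t$, and rescale them to unit size. As $K>n/2$, the usual inequalities for the Sobolev space $H^K$ give
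\begin{equation}\label{eq:alg}
\begin{gathered}
\sup|h|\leq C\|h\|,\qquad [th]\leq C\tau\|h\|,\\
\|h_1h_2\|\leq C\|h_1\|\,\|h_2\|,\qquad [h_1h_2]\leq C\|h_1\|\,[h_2].
\end{gathered}
\end{equation}
They also bound $\|H(x,h)\|$ in terms of $\|h\|$, when $H$ is smooth and its derivatives are bounded for bounded $h$. No constant depends on $\Omega$, and in particular none depends on $s$. The following estimate is proved in the Appendix.

\begin{lemma}\label{lem:linear}
There are $\e_*>0$ and $C$, depending only on $n$, $K$ and the number of components of $u$, with the following property. Let $L$ be an operator of the form (\ref{eq:L}) on $\Omega$, with smooth coefficients satisfying
\begin{equation}\label{eq:ell}
|\xi|\leq1,\qquad \tfrac12\leq g\leq2.
\end{equation}
Let $u$ be smooth with $\tn u<\infty$ and $Lu=B\cdot\partial u+F$. If $\Theta=t(\nabla\xi,\partial g,B)$ satisfies $\|\Theta\|+[\Theta]\leq\e_*$, then
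\[
\tn u\leq C\big(I(u)+\tau\|tF\|\big).
\]
\end{lemma}

We use two standard facts about wave equations, for which see \cite[Chapter 16]{Ta}. The first is \emph{local uniqueness}. Under (\ref{eq:ell}), a smooth function on a bounded pyramid with zero Cauchy data and $|Lh|\leq C(|h|+|\partial h|)$ vanishes. (This also follows from (\ref{eq:identity}), (\ref{eq:coercive}) and Gronwall's inequality.) The second is \emph{continuation}. A quasilinear system such as (\ref{eq:model}) below, with smooth compactly supported data at a time $s>0$, has a smooth solution, compactly supported in $x$. It persists as long as its derivatives of order at most two stay bounded.

We now localize the flow. Let $\p_0$ be a smooth local diffeomorphism defined near $0\in\R^n$ and positive at $0$. After a linear change of the source coordinates, its tensor $g$ is the identity matrix $\mathbf 1$ at $0$. For $\psi=\p_0+f$, equation (\ref{eq:L}) becomes
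\begin{equation}\label{eq:model}
Lf=R_0,
\end{equation}
where $g$ and $R_0$ are functions of $(x,f,\nabla f)$, and $\xi$ is a function of $(x,\nabla f,f_t)$ that vanishes with $f_t$. Multiply $g-\mathbf 1$, $\xi$ and $R_0$ by cut-off functions of their own arguments, equal to one near the origin, so that (\ref{eq:ell}) holds everywhere. From now on (\ref{eq:model}) denotes this modified equation on $\R^n$, which we call the \emph{model at $\p_0$}. It agrees with the flow wherever $x$, $f$ and $\partial f$ are small.

Fix $\ell\geq1$ and write
\[
u=(\nabla^\gamma f)_{|\gamma|\leq\ell},\qquad w=(\nabla^\gamma f_t)_{|\gamma|<\ell}.
\]
Call an expression \emph{tame} if it has the form
\[
H_0(x,u,w)+H_1(x,u,w)\,\partial u,
\]
where the $H_i$ are smooth and are bounded, with all their derivatives, for bounded $(u,w)$. Suppose that $\tn u\leq1$ and $|w|\leq1$. The components of $\nabla w$ are among those of $\partial u$, so $\|(u,w)\|\leq C$. By (\ref{eq:alg}), every tame expression $H$ then satisfies
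\begin{equation}\label{eq:tame}
\|tH\|+[tH]\leq C_H\big(\tau+\tn u\big).
\end{equation}

\begin{proposition}\label{prop:exist}
There are $\e_0>0$ and $C$, depending only on the model, $K$ and $\ell$, with the following property. Let $f_0\in C^\infty_c(\R^n,\R^n)$ and $0<s<\tau$. Put $\theta=s|f_0|_{C^{\ell+K+1}}$, and suppose that
\[
\kappa:=|f_0|_{C^\ell}+\theta+\tau\leq\e_0.
\]
Then the solution of (\ref{eq:model}) with $f=f_0$ and $f_t=0$ at $t=s$ exists on $\R^n\times[s,\tau]$, and
\begin{equation}\label{eq:apriori}
\tn u+\sup|w|\leq C\kappa.
\end{equation}
If $\omega$ is a modulus of continuity for $u(\cdot,s)$ with respect to $|\cdot|_\infty$, then
\begin{equation}\label{eq:modulus}
|u(y,t)-u(y,s)|\leq C\big(\omega(2ct)+\theta+t\big).
\end{equation}
\end{proposition}

\begin{proof}
The derivatives of $g$, $\xi$ and $R_0$ in $x$ of order at most $\ell$ are tame, and so is $g_t$. Apply $\nabla^\gamma$, $|\gamma|\leq\ell$, to (\ref{eq:model}). Each commutator term is such a derivative of $g$ or $\xi$ times a component of $\partial u$. Hence
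\begin{equation}\label{eq:u}
Lu=B\cdot\partial u+F,\qquad B,\ F\ \text{tame}.
\end{equation}
Applying $\nabla^\gamma$ with $|\gamma|<\ell$ shows likewise that $w_t+(N/t)w$ is tame.

Suppose that the solution exists on $[s,\tau']$, $\tau'\leq\tau$, and that $\tn u\leq\eta\leq1$ and $|w|\leq1$ there. If $\eta$ and $\e_0$ are small, then (\ref{eq:tame}) allows us to apply Lemma \ref{lem:linear} to (\ref{eq:u}). Since $I(u)\leq C(|f_0|_{C^\ell}+\theta)$, we obtain $\tn u\leq C_1\kappa$ with $C_1$ independent of $\eta$. Then (\ref{eq:tame}) gives $|(t^Nw)_t|\leq C\kappa t^{N-1}$, and $w=0$ at $t=s$, so $|w|\leq C_2\kappa$.

Choose $\e_0$ so small that $C_1\e_0<\eta$, $C_2\e_0<1$, and the assumed bounds hold strictly at $t=s$. By continuity in $\tau'$ they never fail. Together with the equation, they bound the derivatives of $f$ of order at most two for $t\geq s$. So the solution continues up to time $\tau$, and (\ref{eq:apriori}) holds.

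For (\ref{eq:modulus}), note that $u$ minus the constant $u(y,s)$ also solves (\ref{eq:u}), with the same functions $B$ and $F$. Apply Lemma \ref{lem:linear} to it on the small pyramid $\Omega(y,2ct,s,t)$. There its initial size is at most $C(\omega(2ct)+\theta)$.
\end{proof}

\begin{Rem}\label{rem:gain}
By the Sobolev inequality, (\ref{eq:apriori}) bounds $f(\cdot,t)$ in $C^{\ell+K+1-n}$, and $f_t(\cdot,t)$ in $C^{\ell+K-n}$, for $t$ bounded away from $0$. These bounds are independent of $s$. The high derivatives of $f_0$ enter only through $\theta$, which we can make as small as we please by starting the flow early enough.
\end{Rem}

\section{The regularization theorem}\label{sec:reg}

Given a $C^q$ equivalence, we approximate it by arbitrary smooth maps and let these flow. The approximations are not equivalences, but their defects tend to zero uniformly. Lemmas \ref{lem:defect} and \ref{lem:linear} show that this remains true at a fixed positive time, when the maps have become smoother. We first carry this out for positive maps. Distances between maps into $M'$ are measured through an embedding of $M'$ in a Euclidean space.

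\begin{proposition}\label{prop:positive}
Let $\sigma,\sigma'$ have order $q$, and let $\p$ be a $C^q$ equivalence defined near the closure of a relatively compact open set $U$. Suppose that $\p$ is positive on $\overline U$, for some symmetries $a_i$ and $b_i$ defined near $\overline U$ and $\p(\overline U)$. Then $\p|_U$ is joined to a smooth equivalence by a $C^q$-continuous path of equivalences $U\to M'$, which may be taken arbitrarily $C^q$-close to $\p|_U$.
\end{proposition}

\begin{proof}
We begin by gaining one derivative. Take $K=n+1$ and $\ell=q$. Choose smooth maps $\p_\nu$ converging to $\p$ in $C^q$ near $\overline U$.

Let $x_0\in\overline U$. In coordinates centered at $x_0$, let $\p_0$ be the Taylor polynomial of $\p$ of degree $q$, and form the model at $\p_0$. Note that $\p_0^*\sigma'=\sigma$ at $0$. For small $(x,u,w)$, therefore, the model is the true flow and Lemma \ref{lem:defect} applies, and its coefficients $A$ and $B$ agree with tame expressions. By (\ref{eq:tame}) and (\ref{eq:apriori}), if $r$ and $\kappa$ are small and $2c\tau\leq r$, we may apply Lemma \ref{lem:linear} to (\ref{eq:defect}) on $\Omega(0,r,s,\tau)$, with $F=AZ$. The term $\tau\|tAZ\|\leq C\kappa\tn Z$ is absorbed on the left. Thus there are $r_0>0$ and $\kappa_0\in(0,\e_0]$ such that
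\begin{equation}\label{eq:stable}
\tn Z\leq C\,I(Z)\qquad\text{whenever } r\leq r_0,\ \kappa\leq\kappa_0.
\end{equation}

Let $\chi$ be a cut-off function equal to one on the cube $|x|_\infty\leq1$, and put $\chi_r(x)=\chi(x/r)$. The $q$-jet of $\p-\p_0$ vanishes at $0$, so $|\chi_r(\p-\p_0)|_{C^q}\to0$ as $r\to0$. Fix $r\leq r_0$ making this norm less than $\kappa_0/3$. For large $\nu$ the same bound holds for
\[
f_{0,\nu}=\chi_r(\p_\nu-\p_0).
\]

Finitely many of the open cubes $|x|_\infty<r/2$ cover $\overline U$; let $V$ be their union. Choose $\tau\leq\min(\kappa_0/3,r/2c)$ for all these charts. Choose $s_\nu\to0$ so fast that the numbers $\theta_\nu$ of Proposition \ref{prop:exist} tend to zero in all of them. For large $\nu$ we obtain, on each pyramid $\Omega(0,r,s_\nu,\tau)$, a solution of (\ref{eq:flow}) with initial value $\p_\nu$ and zero initial velocity.

These solutions stay within $C\tau$ of $\p_\nu$. Decrease $\tau$, independently of $\nu$, so that the following holds over each point common to two of the cubes. The backward pyramid of height $\tau$ over the point, taken in one chart, lies in both domains, and both solutions map it into one chart of $M'$. By local uniqueness the solutions agree there. Hence they define a single solution $\psi_\nu$ on $V\times[s_\nu,\tau]$.

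By Remark \ref{rem:gain} and the Arzel\`a--Ascoli theorem, a subsequence of $\psi_\nu(\cdot,t)$ converges in $C^{q+1}(V)$, locally uniformly in $t\in(0,\tau]$, to local diffeomorphisms $\psi^t$. The derivatives of order at most $q$ of the $f_{0,\nu}$ converge uniformly, so they have a common modulus of continuity. Thus (\ref{eq:modulus}) shows that $\psi^t\to\p$ in $C^q$ as $t\to0$.

Let $Z_\nu$ be the defect of $\psi_\nu$. At $t=s_\nu$ it equals $\p_\nu^*\sigma'-\sigma$, which tends to zero uniformly because $\p$ is an equivalence. At the same time $\partial_tZ_\nu=0$, and $s_\nu^k\nabla^kZ_\nu=O(\theta_\nu+s_\nu)$ for $1\leq k\leq K+1$. So $I(Z_\nu)\to0$, and (\ref{eq:stable}) gives $Z_\nu\to0$ uniformly. Hence each $\psi^t$ is an equivalence of class $C^{q+1}$, defined near $\overline U$.

Now iterate. The structures also have order $q+1,q+2,\dots$, and positivity on $\overline U$ survives $C^1$-small changes. For small $\delta>0$ we obtain equivalences $\p^{(k)}$ of class $C^k$, defined near $\overline U$, with $\p^{(q)}=\p$. Each is joined to the next by a path of equivalences of diameter at most $2^{-k}\delta$ in $C^k(\overline U)$. They converge on $U$, with all derivatives, to a smooth equivalence. The concatenation of the paths is the required path.
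\end{proof}

Positivity can always be arranged near a point. To arrange it on a large set we apply that local case to the vector fields $\p^*b_i$. This reduces the regularization of maps to the linear problem of regularizing vector fields, which for volume forms was solved by Zuppa, \cite{Zu}.

\begin{theorem}[Regularization]\label{thm:main}
Let $\sigma$ and $\sigma'$ be homogeneous structures of order $q\geq1$ on $M$ and $M'$, and let $\p:M\to M'$ be an equivalence of class $C^q$. For every relatively compact open set $U\subset M$, the map $\p|_U$ is a $C^q$ limit of smooth equivalences $U\to M'$. These may be chosen to be joined to $\p|_U$ by arbitrarily $C^q$-small paths of equivalences.

In particular, if $M$ and $M'$ are closed, the smooth diffeomorphisms carrying $\sigma$ to $\sigma'$ are $C^k$-dense among those of class $C^k$, for every integer $k\geq q$.
\end{theorem}

\begin{proof}
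Let $x_0\in M$. Choose symmetries $b_1,\dots,b_n$ of $\sigma'$ that form a basis at $\p(x_0)$, and symmetries $a_i$ of $\sigma$ with $a_i(x_0)=(\p^*b_i)(x_0)$. Then $\p$ is positive near $x_0$. By Proposition \ref{prop:positive} it is, near $x_0$, a $C^q$ limit of smooth equivalences.

Let $b$ be any symmetry of $\sigma'$. By the above, the continuous vector field $\beta=\p^*b$ is locally a uniform limit of symmetries of $\sigma$. We regularize it by averaging over flows, in the manner of de Rham, \cite{dR}. Take symmetries $Y_1,\dots,Y_p$ of $\sigma$ that span the tangent spaces on a compact neighborhood of $\overline U$. For small $y\in\R^p$ put
\[
h_y=\exp(y_1Y_1)\circ\dots\circ\exp(y_pY_p),\qquad
a=\int\eta_\delta(y)\,h_y^*\beta\,dy,
\]
where $\eta_\delta$ is a standard mollifier on $\R^p$. Then $a\to\beta$ uniformly near $\overline U$ as $\delta\to0$.

For small $\delta$ the map $y\mapsto h_y(x)$ is a submersion on the support of $\eta_\delta$. Taking $h_y(x)$ locally as part of the variables of integration, we see that $a$ is smooth. Each $h_y^*\beta$ is locally a uniform limit of symmetries, and so solves the linear system $\Lie_Y\sigma=0$ in the sense of distributions. Hence so does $a$, and $a$ is a symmetry near $\overline U$.

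Finally choose symmetries $b_1,\dots,b_m$ of $\sigma'$ that span the tangent spaces along $\p(\overline U)$. The tensor $\sum_i\p^*b_i\otimes\p^*b_i$ is positive definite on $\overline U$. If the symmetries $a_i$ are close enough to $\p^*b_i$, then $\p$ is positive on all of $\overline U$, and Proposition \ref{prop:positive} applies.

For the last statement, regard the structures as having order $k$, and recall that diffeomorphisms of closed manifolds form a $C^1$-open set.
\end{proof}

\subsection{Limits of equivalences}

Proposition \ref{prop:exist} with $\ell=1$ needs only a bound on first derivatives, whatever the order of the structure. This leads to our second theorem.

\begin{theorem}\label{thm:closed}
Let $\sigma$ and $\sigma'$ be homogeneous structures of any order, let $\p:M\to M'$ be a smooth local diffeomorphism, and fix coordinates near $x_0\in M$ and $\p(x_0)$. There is $\e>0$ with the following property. If, on some neighborhood of $x_0$, the map $\p$ is a uniform limit of smooth equivalences $\p_\nu$ with $|D\p_\nu-D\p|\leq\e$, then $\p^*\sigma'=\sigma$ at $x_0$.

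In particular, the smooth equivalences form a $C^1$-closed subset of the smooth local diffeomorphisms.
\end{theorem}

\begin{proof}
Let $q$ be the order and take $K=q+n$. As above, choose symmetries for which $\p$ is positive at $x_0$. Center the coordinates at $x_0$ and form the model at $\p_0=\p$. For small $r$ put $f_{0,\nu}=\chi_r(\p_\nu-\p)$. Then
\[
\sup|f_{0,\nu}|\to0,\qquad \limsup_\nu|f_{0,\nu}|_{C^1}\leq C\e,
\]
with $C$ independent of $r$. Choose $s_\nu\to0$ with $\theta_\nu\to0$. If $\e$ and $\tau$ are small, Proposition \ref{prop:exist} with $\ell=1$ gives solutions $f_\nu$ on $\R^n\times[s_\nu,\tau]$ for large $\nu$, and $\psi_\nu=\p+f_\nu$ solves (\ref{eq:flow}) on $\Omega(0,r,s_\nu,\tau)$.

Each $\psi_\nu(\cdot,t)$ is an equivalence there. Indeed, the set of times up to which this holds is closed and contains $s_\nu$. It is also open, by Lemma \ref{lem:defect} and local uniqueness on small pyramids.

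Let $\tilde f_\nu$ be the solution of the same model with zero data at time $s_\nu$. Apply Proposition \ref{prop:exist} to it with $\ell=K+2$, on each interval $[s_\nu,t]$. After decreasing $\tau$ we get
\begin{equation}\label{eq:tilde}
|\tilde f_\nu(\cdot,t)|_{C^{K+2}}+|\partial_t\tilde f_\nu(\cdot,t)|_{C^{K+1}}\leq Ct.
\end{equation}
Let $L$ be the operator whose coefficients are evaluated on $f_\nu$. Subtracting the two equations shows that $h=f_\nu-\tilde f_\nu$ solves
\[
Lh=B\cdot\partial h+Ah,
\]
where $A$ and $B$ are smooth functions of $(x,f_\nu,\partial f_\nu,\tilde f_\nu,\partial\tilde f_\nu,\nabla\partial\tilde f_\nu)$. By (\ref{eq:apriori}) and (\ref{eq:tilde}), $\|A\|+\|B\|\leq C$. For small $\e$ and $\tau$, Lemma \ref{lem:linear} therefore gives $\tn h\leq C\,I(h)$, and
\[
I(h)\leq C\big(\sup|f_{0,\nu}|+\theta_\nu\big)\to0.
\]

Fix $t\in(0,\tau]$. The functions $h(\cdot,t)$ tend to zero uniformly, and they are bounded in $C^{q+1}$ by Remark \ref{rem:gain} and (\ref{eq:tilde}). So they tend to zero in $C^q$, and
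\[
\limsup_\nu|f_\nu(\cdot,t)|_{C^q}\leq Ct.
\]
Letting $t\to0$, we see that $j^q_{x_0}\p$ is a limit of $q$-jets of equivalences. Hence $\p^*\sigma'=\sigma$ at $x_0$.
\end{proof}

In view of Remark \ref{rem:pg}, the two theorems answer the question of the Introduction.

\begin{corollary}
Let $\cH$ be a closed transitive Lie pseudo-group with determining equations of order $q\geq1$.
\begin{enumerate}
\item Every solution of the determining equations of class $C^k$, $k\geq q$, is near each point a $C^k$ limit of smooth solutions.
\item A smooth local diffeomorphism that is a $C^1$ limit of smooth solutions is a solution. In particular, it preserves the differential invariants of $\cH$ of every order.
\end{enumerate}
\end{corollary}

\subsection{Examples}

\begin{Ex}
Let $G\subset GL(n,\R)$ be any closed subgroup. The standard $G$-structure on an open subset of $\R^n$ admits the translations as symmetries. So every $C^1$ map with $D\p(x)\in G$ for all $x$ is, on relatively compact subsets of its domain, a $C^1$ limit of smooth maps with the same property.
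\end{Ex}

\begin{Ex}
Volume forms, symplectic forms and contact structures on closed manifolds are homogeneous, since divergence free, Hamiltonian and contact vector fields span the tangent spaces. In the first two cases Theorem \ref{thm:main} gives the theorems of Avila and Zehnder.

Several constraints may be imposed together. On a product $X\times Y$ of closed manifolds with volume forms, consider the $C^1$ skew products
\[
(x,y)\mapsto(h(x),k_x(y)),
\]
where $h$ and all $k_x$ are volume preserving diffeomorphisms. They are the diffeomorphisms that preserve the product volume form and the pull-back of the volume form of $X$, when $Y$ is connected. This pair of forms is homogeneous, so such maps are $C^1$ limits of smooth maps of the same kind. The theorem applies equally to any collection of invariant tensors and distributions on a homogeneous space of a Lie group, however large its full automorphism group may be.
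\end{Ex}

Homogeneity cannot be omitted, even for the local statement.

\begin{Ex}
Let $\sigma=\sigma'$ be the vector field $x\partial_x+\lambda y\partial_y$ on $\R^2$, with $1<\lambda<2$. The map $(x,y)\mapsto(x,y+|x|^\lambda)$ is a $C^1$ equivalence. A smooth equivalence on a disc about the origin commutes with the flow $(e^tx,e^{\lambda t}y)$ for $t\leq0$. Letting $t\to-\infty$ in Taylor's formula shows that it is linear. So the map above is not a limit of smooth equivalences on any such disc.
\end{Ex}

For the global statement it is not enough that local symmetries be transitive.

\begin{Ex}
Let $\alpha$ be a Liouville number. Choose $n_j\in\mathbb Z^2$ with $|n_{j+1}|\geq2|n_j|>0$ and $|n_j\cdot(1,\alpha)|\leq|n_j|^{-j}$. The function
\[
k(x,y)=\sum_j|n_j|^{-3/2}\cos\big(2\pi n_j\cdot(x,y)\big)
\]
on the two-torus is $C^1$ and not $C^2$, while $h=k_x+\alpha k_y$ is smooth. On the three-torus put
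\[
\sigma'=\partial_x+\alpha\partial_y,\qquad\sigma=\sigma'-h\,\partial_z.
\]
These vector fields vanish nowhere, so each is homogeneous near every point. The map $\p(x,y,z)=(x,y,z+k)$ is a $C^1$ equivalence. If there were a smooth equivalence $C^1$-close to $\p$, the orbit closures of $\sigma$ would be smooth surfaces transverse to $\partial_z$. But they are the graphs $z=\text{constant}-k$.
\end{Ex}

\section*{Appendix: The linear estimate}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Lemma \ref{lem:linear}, using a multiplier of Morawetz type. Write $g(\nabla v)=g^{jk}\partial_jv\,\partial_kv$. For a smooth scalar function $v$, the product rule gives
\begin{equation}\label{eq:identity}
(t^2v_t+\mu tv)\,Lv=\partial_te+\partial_jJ^j+d+\varrho,
\end{equation}
where
\begin{align*}
e&=\tfrac12t^2\big(v_t^2+g(\nabla v)\big)+\mu tvv_t+\tfrac12\mu(N-1)v^2,\\
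J^j&=-\tfrac12t^2\xi^jv_t^2-\mu t\xi^jvv_t-(t^2v_t+\mu tv)g^{jk}\partial_kv,\\
d&=t\big((N-1-\mu)v_t^2+(\mu-1)g(\nabla v)+\mu v_t\,\xi\cdot\nabla v\big),\\
\varrho&=(\partial_j\xi^j)\big(\tfrac12t^2v_t^2+\mu tvv_t\big)+(t^2v_t+\mu tv)(\partial_jg^{jk})\partial_kv-\tfrac12t^2g_t(\nabla v).
\end{align*}
We use (\ref{eq:N}), (\ref{eq:ell}) and the inequalities
\[
\mu t|vv_t|\leq\tfrac14t^2v_t^2+\mu^2v^2,\qquad |v_t|\,|\nabla v|\leq v_t^2+\tfrac14|\nabla v|^2.
\]
They give
\begin{equation}\label{eq:coercive}
\begin{gathered}
\tfrac14t^2|\partial v|^2+\mu^2v^2\leq e\leq t^2|\partial v|^2+3\mu^2v^2,\\
|J|\leq\tfrac52t^2|\partial v|^2+3\mu t|v|\,|\partial v|\leq ce,\\
d\geq\tfrac14(\mu-2)\,t|\partial v|^2=(2K+1)\,t|\partial v|^2,\\
|\varrho|\leq C|\Theta|\big(t|\partial v|^2+|v|\,|\partial v|\big).
\end{gathered}
\end{equation}
For $0\leq k\leq K$ it follows that
\[
t^{2k}(\partial_te+d)\geq\partial_t(t^{2k}e)+t^{2k+1}|\partial v|^2-6k\mu^2t^{2k-1}v^2.
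\]

Fix $P=P(y,T)$. Multiply (\ref{eq:identity}) by $t^{2k}$ and integrate over $P$. The faces of $P_t$ move inward with speed $c$ and $|J|\leq ce$, so the lateral boundary terms are nonnegative and can be dropped. Let $v$ run through the components of $\nabla^\gamma u$ with $|\gamma|=k$, and sum. Put
\[
E_k=\sum_v\int_{P_T}T^{2k}e\,dx,\qquad D_k=\sum_v\iint_P|t^{k+1}\partial v|^2\dm,\qquad D_{-1}=0.
\]
For $k\geq1$ we have
\begin{equation}\label{eq:lower}
\sum_v\iint_P|t^kv|^2\dm\leq D_{k-1}.
\end{equation}
The bottom slice $P_s$ is a union of $O((T/s)^n)$ boxes with sides between $s$ and $2s$, so its energy is at most $CT^nI(u)^2$. We arrive at
\begin{equation}\label{eq:step}
E_k+D_k\leq C\big(T^nI(u)^2+D_{k-1}+X_k\big),
\end{equation}
where
\[
X_k=\sum_v\iint_P\big(|t^{k+1}\partial v|+|t^kv|\big)\,W_v\dm,\qquad
W_v=|t^{k+2}Lv|+|\Theta|\,|t^{k+1}\partial v|.
\]

It remains to estimate $X_k$. Put $\Lambda=\e_*\tn u+\tau\|tF\|$. By Leibniz' rule, $t^{k+2}L\nabla^\gamma u$ is the sum of $t^k\nabla^\gamma(t^2F)$ and a linear combination of terms
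\[
\big(t^{|\alpha|}\nabla^\alpha\Theta\big)\big(t^{|\alpha'|}\nabla^{\alpha'}(t\partial u)\big),\qquad|\alpha|+|\alpha'|=k.
\]
On a box of unit size we have
\[
|\nabla^\alpha h_1\,\nabla^{\alpha'}h_2|_{L^2}\leq C|h_1|_{H^K}|h_2|_{H^K}\qquad\text{for }|\alpha|+|\alpha'|\leq K,
\]
because $K>n/2$. Cutting the slices into boxes as for (\ref{eq:alg}), we obtain
\[
\iint_PW_v^2\dm\leq CT^n\big(\|\Theta\|\,[t\partial u]+[t^2F]\big)^2\leq CT^n\Lambda^2.
\]
Also $D_k\leq T^n\tn u^2$ for all $k\leq K$. So the Cauchy--Schwarz inequality and (\ref{eq:lower}) bound every term of $X_k$ by $CT^n\Lambda\tn u$, except the term of $X_0$ with the factor $|v|$.

This remaining term is where we need the bound on $[\Theta]$. For $k=0$ we have $W_v\leq C|\Theta|\,|t\partial u|+t^2|F|$, and hence
\[
\iint_P|v|\,W_v\dm\leq C\,T^n\sup|u|\,\big([\Theta]\,[t\partial u]+\tau\sup|tF|\big)\leq CT^n\Lambda\tn u.
\]

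Induction on $k$ in (\ref{eq:step}) now gives
\[
E_k+D_k\leq CT^n\big(I(u)^2+\Lambda\tn u\big),\qquad 0\leq k\leq K.
\]
Divide by $T^n$ and take the supremum over $(y,T)\in\Omega$. By the lower bound for $e$ in (\ref{eq:coercive}),
\[
\tn u^2\leq C\big(I(u)^2+\e_*\tn u^2+\tau\|tF\|\,\tn u\big).
\]
Since $\tn u$ is finite, the choice $\e_*=1/(2C)$ proves the lemma. \qed

\end{document}
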